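\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nonexistence of finite-time blow-up for equivariant\\ Schr\"odinger maps from $\R^2$ to $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth $D$-equivariant Schr\"odinger maps from $\R^2$ to $S^2$ exist for all time when $D\ge2$, whatever their energy and degree. Blow-up is known to occur for $D=1$. The corresponding theorem for the harmonic map heat flow rests on the dissipation of energy, which is absent here. We replace it by a scale-invariant space-time estimate for the tension field, valid for all $D\geq 1$ and for arbitrarily large data. This estimate comes from a positive virial identity, truncated in the frequency dual to $\log r$. A modulation analysis of the outermost bubble then excludes concentration.
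\end{abstract}

\noindent\textbf{Keywords:} Schr\"odinger map, Landau--Lifshitz equation, harmonic map, equivariant, blow-up, Morawetz estimate.

\tableofcontents

\section{Introduction}

This paper concerns the global existence of smooth solutions to the Schr\"odinger map equation from the plane to the 2-sphere,
\begin{equation}\label{SM}
\Phi_t=\Phi\times\Delta\Phi,\qquad \Phi(\cdot,0)=\Phi_0,\qquad \Phi:\R^2\times[0,T)\to S^2\subset\R^3 .
\end{equation}
It is the Hamiltonian flow of the energy
\[
E(\Phi)=\frac12\int_{\R^2}|\nabla\Phi|^2dx,
\]
whose gradient flow is the harmonic map heat flow. The two flows have the same scaling and the same stationary solutions. We consider $D$-equivariant maps, with $D\ge1$ an integer:
\[
\Phi(re^{i\theta},t)=e^{D\theta R}\,v(r,t),\qquad Rv=e_3\times v,\qquad v(r,t)\in S^2 .
\]

For the heat flow, it is now known which equivariance classes allow finite-time blow-up. Chang, Ding and Ye (\cite{CDY}) found blow-up for $D=1$. Kim and Merle (\cite{KM}) excluded it on the plane for $D\ge3$. Samuelian (\cite{Sam}) excluded it for $D\ge2$ on the disc with time-dependent boundary data, and Jeong and Kim (\cite{JK}) treated $D=2$ on the plane. All these nonexistence proofs use the bound $\iint|\Phi_t|^2<\infty$ provided by dissipation. It yields a bubble decomposition (see \cite{JL}) and controls the errors in the modulation equations.

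Much less is known for \eqref{SM}. Finite-time blow-up for $D=1$ was constructed by Merle, Rapha\"el and Rodnianski (\cite{MRR}) and by Perelman (\cite{Per}). Global existence holds for small energy (\cite{CSU}, \cite{BIKT1}), for radial maps (\cite{GK}), and for $1$-equivariant maps below the energy of the ground state (\cite{BIKT2}). It also holds in a small neighbourhood of a harmonic map. This is due to Gustafson, Kang and Tsai (\cite{GKT}) for $D\geq4$, to Gustafson, Nakanishi and Tsai (\cite{GNT}) for $D\ge3$, and to Bejenaru, Pillai and Tataru (\cite{BPT}) for $D=2$. At large energy, several bubbles may concentrate at once and interact with large radiation. To our knowledge, blow-up had not been excluded in that regime for any $D\geq2$.

We show that the dichotomy between $D=1$ and $D\ge2$ found for the heat flow holds for \eqref{SM} as well.

\begin{theorem}[Nonexistence of finite-time blow-up]\label{thm:main}
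Let $D\ge2$, and let $\Phi_0:\R^2\to S^2$ be $D$-equivariant with $\nabla\Phi_0\in H^k(\R^2)$ for all $k\ge0$. Then the solution of \eqref{SM} is smooth for all time.
\end{theorem}

The substitute for dissipation is an a priori estimate that holds in every equivariance class. We state here its most geometric part; the full estimate is Theorem \ref{thm:L2}. Let
\[
\mathcal H=|\Phi_{x_1}|^2-|\Phi_{x_2}|^2-2i\,\Phi_{x_1}\cdot\Phi_{x_2}
\]
be the Hopf differential.

\begin{theorem}[Space-time bound]\label{thm:hopf}
Let $D\ge1$, let $\Phi_0$ be $D$-equivariant with $\nabla\Phi_0\in H^k(\R^2)$ for all $k\geq0$, and let $T\le\infty$ be the maximal time of existence. Then
\[
\int_0^T\!\!\int_{\R^2}|\mathcal H|^2\,dx\,dt\le C\big(D,E(\Phi_0)\big).
\]
\end{theorem}

\begin{remark}
There is no restriction on the energy or on the degree. By \cite{MRR} and \cite{Per}, smooth solutions of finite energy can blow up when $D=1$.
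\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not exclude concentration as $t\to\infty$. We do not treat data that merely have finite energy.
\end{remark}

Here is an outline of the proof. Let $\tau$ be the tension field. A computation gives the formal identity
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int_{\R^2}|x|^2\,\frac{|\nabla\Phi|^2}2\,dx=\int_{\R^2}\big(4|\tau|^2+|\mathcal H|^2\big)dx
\end{equation}
for equivariant solutions. For radial maps, this positivity was used by Gustafson and Koo (\cite{GK}). The identity cannot be applied as it stands, because the first derivative of the second moment is not bounded by the energy. We therefore truncate it at a large frequency $L$ in the variable $s=\log r$. In this variable, bubbles of all scales have bounded frequency, whereas radiation far from its focus has high frequency. The truncation acts only on the tension field, so the errors vanish to second order on harmonic maps. They are absorbed by means of a Strichartz estimate. This occupies Sections \ref{sec:str} and \ref{sec:L2}.

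Bounded functions of the dilation generator are a known tool in scattering theory (see \cite{Sof}), and the truncation is in the spirit of the $I$-method (\cite{CKSTT}). The use of Strichartz estimates on frequency-dependent time intervals follows \cite{BGT}.

In Section \ref{sec:bubble} we show that, near a finite blow-up time, either there is no bubble or there is a well-defined outermost one, of scale $\lambda(t)\to0$. In Section \ref{sec:coer} we exclude the first case and estimate the distance to the bubble in the second. In Section \ref{sec:mod} we prove that changing $\lambda$ by a fixed factor uses up at least $c/|\log\lambda|$ of the space-time norm. These amounts are not summable.

The correction of the modulation equation by a normal form comes from \cite{GNT}; it is also used in \cite{KM} and \cite{Sam}. As in \cite{Sam}, a logarithmic loss in the borderline case is affordable. When $D=2$ the phase of the bubble has to be followed together with its scale, a difficulty met in \cite{BPT}. We deal with it by one correction at each dyadic radius.

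\section{Notation}

\subsection{Local theory}

\begin{proposition}[Local existence and continuation]\label{prop:local}
Let $\nabla\Phi_0\in H^k$ for all $k$. Then \eqref{SM} has a unique maximal solution with $\nabla\Phi\in C([0,T);H^k)$ for all $k$, and its energy is constant. If $T<\infty$, then $\int_0^T\|\nabla\Phi\|_{L^\infty}^2dt=\infty$.
\end{proposition}

\begin{proof}
Existence and uniqueness, with a lifespan bounded below in terms of one fixed Sobolev norm of $\nabla\Phi_0$, are proved in \cite{DW} and \cite{McG}. We recall the argument for the last assertion. Let $\mathbf D$ be the covariant derivative along $\Phi$ and $\psi=\nabla\Phi$. Commuting derivatives gives
\[
\mathbf D_t\mathbf D^k\psi=\Phi\times\mathbf D_j\mathbf D_j\mathbf D^k\psi+\sum_{k_1+k_2+k_3=k}O\big(|\mathbf D^{k_1}\psi||\mathbf D^{k_2}\psi||\mathbf D^{k_3}\psi|\big).
\]
The covariant Gagliardo--Nirenberg inequality yields $\frac d{dt}\|\mathbf D^k\psi\|_2\le C_k\|\psi\|_\infty^2\|\mathbf D^k\psi\|_2$. These norms control the Sobolev norms of $\nabla\Phi$ (see \cite{DW}), so Gronwall's inequality concludes.
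\end{proof}

By uniqueness, equivariance is preserved. We regard $v$ as a function of $t$ and $s=\log r$. It solves
\begin{equation}\label{red}
e^{2s}v_t=v\times(v_{ss}+D^2R^2v).
\end{equation}
This equation is invariant under $v(t,s)\mapsto v(\ell^2t,s+\log\ell)$ and under $v\mapsto(v_1,-v_2,-v_3)$.

From now on, norms are taken in $s\in\R$ with respect to $ds$, and
\[
\|f\|_*=\|e^{-s}f\|_2 .
\]
Implicit constants depend only on $D$ and $E(\Phi_0)$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$. We shall often use that multiplication by a bounded function with derivative in $L^2$ is bounded on $H^1(\R)$ and on $H^{-1}(\R)$.

\subsection{The equations in a parallel frame}

As in \cite{CSU}, take an orthonormal frame $(e,v\times e)$ of $T_vS^2$ that is parallel in $s$. We use it to identify tangent vectors with complex numbers. Thus $v\times$ becomes multiplication by $i$, and the scalar product is $\ip ab=\Re(\bar ab)$. Let $z=v\cdot e_3$, and let $\Psi$ and $\eta$ represent the tangent vectors $v_s$ and $zv-e_3$. Then
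\begin{equation}\label{sder}
|\eta|^2=1-z^2,\qquad \eta_s=z\Psi,\qquad z_s=-\ip\Psi\eta,\qquad E=\pi\int\big(|\Psi|^2+D^2|\eta|^2\big)ds .
\end{equation}
Put
\[
g=D^2z\eta,\qquad\sigma=\Psi_s-g,\qquad h=e^{-s}\sigma,\qquad\tau=e^{-2s}\sigma .
\]
Here $\tau$ is the tension field, and \eqref{red} says that $v_t$ is represented by $i\tau$.

Let $A=e_t\cdot(v\times e)$. From $e_s=-(e\cdot v_s)v$ one finds $A_s=-\ip\tau\Psi$. After a time-dependent rotation of the frame, $A=\int_s^\infty\ip\tau\Psi\,ds'$. Then $\eta_t=iz\tau-iA\eta$ and $z_t=-\ip{i\tau}\eta$, and
\begin{equation}\label{tder}
\Psi_t=i\tau_s-iA\Psi,\qquad g_t=M\tau-iAg,\qquad My:=D^2\big(iz^2y-\ip{iy}\eta\,\eta\big).
\end{equation}
The functions $P=\Psi-D\eta$ and $Q=\Psi+D\eta$ satisfy
\begin{equation}\label{PQ}
P_s+DzP=\sigma=Q_s-DzQ .
\end{equation}
Let $F=\bar PQ=F_1+iF_2$, so that $|\mathcal H|=e^{-2s}|F|$. We have
\begin{equation}\label{F}
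F_1=|\Psi|^2-D^2|\eta|^2,\quad F_2=2D\ip{i\Psi}\eta,\quad \partial_sF_1=2\ip\Psi\sigma,\quad\partial_sF_2=2D\ip{i\sigma}\eta .
\end{equation}
Hence $A=-\frac12e^{-2s}F_1+\int_s^\infty e^{-2s'}F_1\,ds'$. Young's inequality and $\|F_1\|_1\lesssim1$ give
\begin{equation}\label{A}
\|e^sA\|_2\lesssim\|F_1\|_*,\qquad |A|\lesssim e^{-2s}(1+|\Psi|^2).
\end{equation}

On compact subintervals of $[0,T)$, the functions $h,\tau,\tau_s,e^{-s}F$ are bounded in $L^2$, $A$ is bounded, and $\Psi,g\in C^1_tL^2$. This follows from Proposition \ref{prop:local} and equivariance, and it justifies the integrations by parts below.

\subsection{The truncation}

Let $L$ be a large parameter. Until the end of Section \ref{sec:L2}, implicit constants do not depend on $L$. Define
\[
f(\xi)=\int_0^\xi\Big(1+\frac{y^2}{L^2}\Big)^{-5/8}dy,\qquad S(\xi)=\frac{f(\xi)}\xi,\qquad U(\xi)=\frac{1-S(\xi)}{i\xi}.
\]
These functions are holomorphic in $\{2|\Im\xi|<L+|\Re\xi|\}$, where
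\begin{equation}\label{symb}
|S(\xi)|\lesssim\langle\xi/L\rangle^{-1},\qquad|U(\xi)|\lesssim L^{-1}\langle\xi/L\rangle^{-1}.
\end{equation}
We also write $S$ and $U$ for the corresponding Fourier multipliers in $s$. The operators $S$ and $iU$ are self-adjoint, and $\partial_sU=1-S$. Conjugation by the weight shifts the symbol: $e^{-s}Se^s$ has symbol $S(\xi-i)$, and likewise for $U$. Set
\[
\sigma^\flat=S\sigma,\qquad\rho=U\sigma,\qquad Y=\Psi-\rho=S\Psi+Ug .
\]
Then
\begin{equation}\label{split}
\sigma=\rho_s+\sigma^\flat,\qquad Y_s=\sigma^\flat+g .
\end{equation}
Note that $\rho$ and $\sigma^\flat$ vanish when $\Phi$ is harmonic. The two basic quantities are
\[
K(t)=\int\langle\xi/L\rangle^{-5/4}|\hat h(t,\xi)|^2d\xi,\qquad X(t)=\|e^{-s}\rho(t)\|_\infty ,
\]
where the Fourier transform is unitary. Both are bounded on compact subintervals of $[0,T)$. From \eqref{symb}, the energy bound and $\|Y\|_\infty^2\le\|Y\|_2\|Y_s\|_2$, we obtain
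\begin{gather}
\|\rho\|_2+\|Y\|_2\lesssim1,\qquad\|\sigma^\flat\|_2\lesssim L,\qquad\|Y\|_\infty\lesssim L^{1/2},\label{bd1}\\
\|\sigma^\flat\|_*\lesssim K^{1/2},\qquad\|\rho\|_*\lesssim L^{-1}K^{1/2}.\label{bd2}
\end{gather}

\section{A Strichartz Estimate}\label{sec:str}

The Sobolev inequality gives $X\lesssim L^{-1/2}$ times a norm of $h$, which is just too weak for our purpose. Dispersion improves the exponent.

\begin{proposition}\label{prop:str}
For every $T_1<T$,
\[
\int_0^{T_1}X^2dt\lesssim L^{-4/3}\int_0^{T_1}\big(K+\|F_1\|_*^2\big)dt+L^{-2/3}.
\]
\end{proposition}

\begin{proof}
Fix an even function $0\le\varphi\in C_c^\infty(-\frac12,\frac12)$ of integral one. For $\mu\ge1$ put
\[
\varphi_\mu=\mu\varphi(\mu\,\cdot),\qquad h_\mu=\varphi_\mu*h,\qquad n_\mu=\|\langle\xi/\mu\rangle^{-1}\hat h\|_2 .
\]
We first show that
\begin{equation}\label{hmu}
\int_0^{T_1}\|h_\mu\|_\infty^2dt\lesssim\mu^{2/3}\int_0^{T_1}\big(n_\mu^2+\|F_1\|_*^2\big)dt+\mu^{4/3}.
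\end{equation}

By \eqref{tder},
\[
e^{2s}h_t=i(\partial_s-1)^2h-Mh-i(\partial_s-1)(e^sA\Psi)+ie^sAg .
\]
The function $e^{2s}\partial_th_\mu$ is the convolution of the right-hand side with $\tilde\varphi_\mu=e^{2s}\varphi_\mu$. Hence $e^{2s}\partial_th_\mu=i\partial_s^2h_\mu+H_1+H_2$, where
\begin{align*}
H_1&=i(\tilde\varphi_\mu-\varphi_\mu)*h_{ss}+\tilde\varphi_\mu*(ih-2ih_s-Mh),\\
H_2&=\tilde\varphi_\mu*\big(ie^sAg-i(\partial_s-1)(e^sA\Psi)\big).
\end{align*}
The Fourier transforms of $\varphi_\mu$, $\tilde\varphi_\mu$ and $\mu(\tilde\varphi_\mu-\varphi_\mu)$ are $O(\langle\xi/\mu\rangle^{-3})$. By \eqref{sder}, $\|Mh\|_{H^{-1}}\lesssim\|h\|_{H^{-1}}\le n_\mu$. Using also \eqref{A}, we get
\begin{equation}\label{H12}
\|h_\mu\|_2\lesssim n_\mu,\qquad\|\partial_sh_\mu\|_2+\|H_1\|_2\lesssim\mu n_\mu,\qquad\|H_2\|_1\lesssim\mu\|F_1\|_* .
\end{equation}

Take $\omega\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. For $j\in\mathbb Z$ let
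\[
y_j(t',x)=\omega(\log x)\,h_\mu(e^{2j}t',j+\log x),\qquad 0\le t'\le e^{-2j}T_1,
\]
extended by zero to $x\in\R$. It solves $\partial_{t'}y_j=i\partial_x^2y_j+H_{1,j}+H_{2,j}$. The sources are supported in $|\log x|\le1$, and at corresponding points
\[
|H_{1,j}|\lesssim|h_\mu|+|\partial_sh_\mu|+|H_1|,\qquad|H_{2,j}|\lesssim|H_2| .
\]
We use the Strichartz estimate on the line (see \cite{KT}): for any interval $I$ and any $t_*\in I$,
\[
\|y_j\|_{L^4_IL^\infty}\lesssim\|y_j(t_*)\|_2+\|H_{1,j}\|_{L^1_IL^2}+\|H_{2,j}\|_{L^{4/3}_IL^1}.
\]
Let $\delta=\mu^{-4/3}$. If $|I|\le2\delta$, H\"older's inequality in time gives
\[
\|y_j\|_{L^2_IL^\infty}^2\lesssim\delta^{1/2}\|y_j(t_*)\|_2^2+\delta^{3/2}\|H_{1,j}\|_{L^2_IL^2}^2+\delta\|H_{2,j}\|^2_{L^2_IL^1}.
\]
If $e^{-2j}T_1\ge\delta$, divide $[0,e^{-2j}T_1]$ into intervals with lengths in $[\delta,2\delta]$. In each of them choose $t_*$ with $\|y_j(t_*)\|_2^2\le\delta^{-1}\|y_j\|^2_{L^2_IL^2}$. If $e^{-2j}T_1<\delta$, use a single interval and $t_*=0$. Multiply by $e^{2j}$, sum over the intervals and over $j$, and apply \eqref{H12}:
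\[
\int_0^{T_1}\|h_\mu\|_\infty^2dt\lesssim\int_0^{T_1}\Big((\delta^{-1/2}+\delta^{3/2}\mu^2)n_\mu^2+\delta\mu^2\|F_1\|_*^2\Big)dt+\delta^{1/2}\|e^sh_\mu(0)\|_2^2 .
\]
Since $\|e^sh_\mu\|_2=\|(e^s\varphi_\mu)*\sigma\|_2\lesssim\mu\|\sigma\|_{H^{-1}}\lesssim\mu$, this is \eqref{hmu}.

Now let $1=\sum_\mu\Pi_\mu(\xi)$, $\mu=1,2,4,\dots$, be a Littlewood--Paley partition of unity with $\Pi_\mu$ supported in $|\xi|\le2\mu$. On this set the multiplier of convolution with $\varphi_\mu$ is at least $\cos1$. By \eqref{symb} and Cauchy's estimates, $|\partial_\xi^kU(\xi-i)|\le C_k(L+|\xi|)^{-1-k}$. Therefore $U(\xi-i)\Pi_\mu(\xi)\hat h$ is the Fourier transform of the convolution of $h_\mu$ with a kernel whose $L^1$ norm is $O((L+\mu)^{-1})$. It follows that
\[
X\lesssim\sum_\mu(L+\mu)^{-1}\|h_\mu\|_\infty .
\]
Finally, $n_\mu\le\langle\mu/L\rangle^{5/8}K^{1/2}$. As $\frac13+\frac58<1$,
\[
\sum_\mu\frac{\mu^{1/3}\langle\mu/L\rangle^{5/8}}{L+\mu}\lesssim L^{-2/3},\qquad\sum_\mu\frac{\mu^{2/3}}{L+\mu}\lesssim L^{-1/3}.
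\]
The proposition follows from \eqref{hmu} and Minkowski's inequality.
\end{proof}

\section{$L^2$-estimate for the tension field}\label{sec:L2}

\begin{theorem}[A priori estimate]\label{thm:L2}
Let $D\ge1$. There is $L=L(D,E(\Phi_0))$ for which
\[
\int_0^T\big(K+X^2+\|F\|_*^2\big)dt\le C\big(D,E(\Phi_0)\big).
\]
\end{theorem}

Since $\int_{\R^2}|\mathcal H|^2dx=2\pi\|F\|_*^2$, this contains Theorem \ref{thm:hopf}.

\begin{proof}
Write $(a,b)=\int\ip ab\,ds$, and consider
\[
\mathcal G=(iY,\sigma)=(i\Psi,S\Psi_s)+\big(i(1-2S)\Psi,g\big)-(iUg,g).
\]
For $L=\infty$ this would be the virial functional behind \eqref{virial}. By \eqref{symb}, $|\mathcal G|\lesssim L$. The first and third quadratic forms are symmetric, and all three are bounded on $L^2$. Hence
\[
\mathcal G'=(i\Psi_t,2\sigma^\flat+g)+\big(i(2\rho-\Psi),g_t\big).
\]
Inserting \eqref{tder} gives $\mathcal G'=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
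\begin{align*}
\mathrm I&=-2(\tau_s,\sigma^\flat),&\mathrm{II}&=-(\tau_s,g)-(i\Psi,M\tau)+2(A\Psi,g),\\
\mathrm{III}&=2(i\rho,M\tau),&\mathrm{IV}&=2(A\Psi,\sigma^\flat)-2(A\rho,g).
\end{align*}

\emph{The first term.} We have $\mathrm I=2(h,e^{-s}\partial_sSe^sh)$, and the operator here has symbol $if(\xi-i)$. For $L$ large,
\[
\Re\big(if(\xi-i)\big)=\int_0^1\Re\Big(1+\frac{(\xi+iy)^2}{L^2}\Big)^{-5/8}dy\ge\frac12\langle\xi/L\rangle^{-5/4}.
\]
Thus $\mathrm I\ge K$.

\emph{The second term.} By \eqref{sder}, $g_s=D^2(z^2\Psi-\ip\Psi\eta\eta)$ and $2\ip\Psi g=D^2\partial_s|\eta|^2$. Integrating by parts and using $A_s=-\ip\tau\Psi$,
\[
\mathrm{II}=D^2\int\Big(\ip{i\tau}\eta\ip{i\Psi}\eta-\ip\tau\eta\ip\Psi\eta+|\eta|^2\ip\tau\Psi\Big)ds .
\]
Now $|\eta|^2\ip\tau\Psi=\ip\tau\eta\ip\Psi\eta+\ip{i\tau}\eta\ip{i\Psi}\eta$. So, by \eqref{F},
\[
\mathrm{II}=2D^2\int\ip{i\tau}\eta\ip{i\Psi}\eta\,ds=\frac12\int e^{-2s}F_2\,\partial_sF_2\,ds=\frac12\|F_2\|_*^2 .
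\]

\emph{The third term.} The bilinear form
\[
\ip{iy}{My'}=D^2\big(z^2\ip y{y'}-\ip{iy}\eta\ip{iy'}\eta\big)
\]
is symmetric. Its coefficients are bounded, and their derivatives are $O(|\Psi|)$. Write $\tau=e^{-2s}(\rho_s+\sigma^\flat)$ and integrate the part containing $\rho_s$ by parts. With \eqref{bd2},
\[
|\mathrm{III}|\lesssim\int e^{-2s}\big(|\rho||\sigma^\flat|+(1+|\Psi|)|\rho|^2\big)ds\lesssim L^{-1}K+L^{-1}XK^{1/2}.
\]

\emph{The fourth term.} Let $F_1^\flat=|Y|^2-D^2|\eta|^2$. Then $F_1-F_1^\flat=\ip{\Psi+Y}\rho$, and \eqref{split} gives
\[
\partial_sF_1^\flat=2\ip Y{\sigma^\flat}-2\ip\rho g .
\]
By \eqref{bd1} and \eqref{bd2},
\begin{equation}\label{Fflat}
\|F_1-F_1^\flat\|_*\lesssim X,\qquad\|\partial_sF_1^\flat\|_*\lesssim L^{1/2}K^{1/2}.
\end{equation}
Since $\Psi=Y+\rho$, we have $\mathrm{IV}=\int A\,\partial_sF_1^\flat\,ds+2(A\rho,\sigma^\flat)$. As $A_s=-\frac12e^{-2s}\partial_sF_1$,
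\[
\int A\,\partial_sF_1^\flat\,ds=\frac12\int e^{-2s}F_1^\flat\,\partial_sF_1\,ds=\frac12\|F_1^\flat\|_*^2-\frac12\int(F_1-F_1^\flat)\,\partial_s(e^{-2s}F_1^\flat)\,ds .
\]
By \eqref{Fflat}, the last integral is $O(X\|F_1^\flat\|_*+L^{1/2}XK^{1/2})$. Next, \eqref{A} gives $|A|\lesssim e^{-2s}(1+|Y|^2+|\rho|^2)$, so that
\begin{align*}
|(A\rho,\sigma^\flat)|&\lesssim\|\rho\|_*\|\sigma^\flat\|_*+\|Y\|_\infty\|Y\|_2X\|\sigma^\flat\|_*+X^2\|\rho\|_2\|\sigma^\flat\|_2\\
&\lesssim L^{-1}K+L^{1/2}XK^{1/2}+LX^2 .
\end{align*}

We add the four terms, apply Young's inequality, and use \eqref{Fflat} to replace $F_1^\flat$ by $F_1$. For $L$ large,
\[
\mathcal G'\ge\frac18\big(K+\|F\|_*^2\big)-CLX^2 .
\]
Integrate over $[0,T_1]$ and apply Proposition \ref{prop:str}:
\[
\int_0^{T_1}\big(K+\|F\|_*^2\big)dt\lesssim L+L^{-1/3}\int_0^{T_1}\big(K+\|F\|_*^2\big)dt .
\]
The integral is finite, so it can be absorbed once $L$ is fixed large enough. The bound for $X$ then follows from Proposition \ref{prop:str}. Let $T_1\to T$ to conclude.
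\end{proof}

\section{The outermost bubble}\label{sec:bubble}

From now on $D\ge2$, $L$ is fixed as in Theorem \ref{thm:L2}, and we assume for a contradiction that $T<\infty$. Implicit constants may depend on $L$. Put $\Gamma_0=K+X^2+\|F\|_*^2\in L^1(0,T)$.

Let $W(v)=(v_1+iv_2)/(1+z)$ be the stereographic coordinate. It maps $\eta$ to $dW(\eta)=W$, so that
\begin{equation}\label{dW}
W_s+DW=dW(Q).
\end{equation}
For $Z\in\mathbb C\setminus\{0\}$, let $V_Z(s)$ be the stationary solution with coordinate $W=Ze^{-Ds}$.

\begin{lemma}[Slow variation]\label{lem:slow}
We have $\|e^sv_t\|_{H^{-1}}\lesssim\Gamma_0^{1/2}$. For $t<t'<T$ and all $s$,
\[
|v(t',s)-v(t,s)|\lesssim\Big(e^{-2s}(t'-t)\int_t^{t'}\Gamma_0\Big)^{1/8}.
\]
\end{lemma}

\begin{proof}
The vector $e^sv_t$ is represented by $ih$. The frame is bounded with derivative in $L^2$, and $\|h\|^2_{H^{-1}}\le K$. This gives the first bound. Hence the difference $v(t')-v(t)$, cut off to a unit neighbourhood of $s$, has $H^{-1}$ norm $\lesssim e^{-s}\big((t'-t)\int_t^{t'}\Gamma_0\big)^{1/2}$. Its $H^1$ norm is bounded. Interpolation gives the second bound.
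\end{proof}

In particular, $v(t)$ converges locally uniformly to a profile $v(T)$ of finite energy. Such a profile tends to $\pm e_3$ as $s\to-\infty$, and by symmetry we may assume that the limit is $e_3$. Fix $s_0\le0$ such that $z(T,s)\ge3/4$ for $s\le s_0$, and put
\[
\Gamma=\Gamma_0+e^{-2s_0}\in L^1(0,T),\qquad\lambda(t)=\sup\{e^s:\ s\le s_0,\ z(t,s)\le0\},
\]
with $\sup\emptyset=0$. Let $\kappa>0$. By Lemma \ref{lem:slow}, if $t$ is close to $T$, then $z(t,s)\ge1/2$ whenever $\kappa\sqrt{T-t}\le e^s\le e^{s_0}$. Therefore
\begin{equation}\label{lamsmall}
\lambda(t)=o(\sqrt{T-t}).
\end{equation}

\begin{lemma}[Identification of the profile]\label{lem:bubble}
There is $t_*<T$ such that either $\lambda=0$ on $[t_*,T)$ or $\lambda>0$ on $[t_*,T)$. In the second case:
\begin{enumerate}
\item[(i)] for every $k>0$, $\displaystyle\inf_{|Z|=1}\ \sup_{|s|\le k}|v(t,s+\log\lambda(t))-V_Z(s)|\to0$ as $t\to T$;
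\item[(ii)] every $t\in[t_*,T)$ has a neighbourhood on which $|\log\lambda-\log\lambda(t)|\le1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_n\to T$ with $\lambda_n=\lambda(t_n)>0$. By \eqref{lamsmall} we can choose $t_n'\in[t_n,t_n+\lambda_n^2]$ with $\lambda_n^2\Gamma(t_n')\le\int_{t_n}^T\Gamma\to0$. Translate $s$ by $\log\lambda_n$. By Lemma \ref{lem:slow}, $v(t_n)-v(t_n')\to0$ locally uniformly.

At the times $t_n'$, we have $\rho\to0$ locally uniformly and $\sigma^\flat\to0$ in $L^2_{loc}$. Moreover $v$, the frame and $Y$ are bounded in $H^1_{loc}$. Along a subsequence they converge locally uniformly. By \eqref{split}, the limit is a finite-energy solution of $\sigma=0$. For this limit $F$ is constant by \eqref{F} and is integrable, so $F=0$. By \eqref{PQ}, either $P\equiv0$ or $Q\equiv0$. The limit also satisfies $z(0)=0$ and $z\ge0$ on $[0,\infty)$. Hence it is $V_Z$ with $|Z|=1$. This proves (i) along the times at which $\lambda>0$.

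Let $t$ be close to $T$ with $\lambda(t)>0$. Then $z(t,\log\lambda(t)-\frac14)<0$ by (i), and $z(t,\cdot)>0$ on $[\log\lambda(t)+\frac14,s_0]$ by definition. Both properties persist at nearby times, which proves (ii). If instead $\lambda(t)=0$, then $\Phi(0,t)=e_3$ and $\Phi_3(\cdot,t)>0$ on the closed disc of radius $e^{s_0}$. This persists as well. So $\{\lambda>0\}$ is open and closed in $[t_*,T)$.
\end{proof}

\section{Coercivity}\label{sec:coer}

The functions $P^\flat=P-\rho=Y-D\eta$ and $Q^\flat=Q-\rho=Y+D\eta$ are bounded by \eqref{bd1}. By \eqref{PQ} and \eqref{split},
\begin{equation}\label{PQflat}
\partial_sP^\flat+DzP^\flat=\sigma^\flat-Dz\rho,\qquad\partial_sQ^\flat-DzQ^\flat=\sigma^\flat+Dz\rho .
\end{equation}
Both right-hand sides have $\|\cdot\|_*$ norm $O(\Gamma^{1/2})$. Since $\int(1-|z|)\,ds\le\int|\eta|^2ds\lesssim1$,
\begin{equation}\label{kernel}
\exp\Big(-D\int_s^{s'}|z|\Big)\simeq e^{-D(s'-s)},\qquad s\le s'.
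\end{equation}

\begin{lemma}\label{lem:Q}
Let $J=(\log\lambda(t)-6,s_0)$, with $\log0=-\infty$. Then
\[
\|e^{-s}Q\|_{L^2(J)}+\|e^{-s}Q^\flat\|_{L^\infty(\bar J)}\lesssim\Gamma^{1/2}.
\]
\end{lemma}

\begin{proof}
On $J$ we have $z\ge0$, except on an interval of length at most $6$. Integrate the second equation in \eqref{PQflat} from $s_0$ and use \eqref{kernel}:
\[
e^{-s}|Q^\flat(s)|\lesssim e^{-s_0}e^{-(D-1)(s_0-s)}+\int_s^{s_0}e^{-(D-1)(s'-s)}\,e^{-s'}\big(|\sigma^\flat|+|\rho|\big)ds' .
\]
Since $D>1$, Young's inequality bounds the right-hand side by $C\Gamma^{1/2}$ in $L^2\cap L^\infty$. Finally $Q=Q^\flat+\rho$.
\end{proof}

\begin{corollary}[A bubble is present]\label{cor:present}
We have $\lambda>0$ on $[t_*,T)$.
\end{corollary}

\begin{proof}
Otherwise $z>0$ on $(-\infty,s_0]$ for all $t\geq t_*$. Integrating the first equation in \eqref{PQflat} from $-\infty$ gives $e^{-s}|P^\flat|\lesssim\Gamma^{1/2}$ for $s\le s_0$. The same holds for $Q^\flat$ by Lemma \ref{lem:Q}. For $s\ge s_0$ both bounds are trivial, as $\Gamma\geq e^{-2s_0}$. Hence
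\[
\|\nabla\Phi\|_{L^\infty}\lesssim\big\|e^{-s}(|P^\flat|+|Q^\flat|+|\rho|)\big\|_\infty\lesssim\Gamma^{1/2}.
\]
This contradicts Proposition \ref{prop:local}.
\end{proof}

We call $[t_0,t_1]\subset[t_*,T)$ a \emph{window} if $|\log\lambda(t)-\log\lambda(t_0)|\le2$ on it. We only consider windows with $t_0$ close to $T$. The notation $o(1)$ refers to $t_0\to T$, uniformly on the window.

Given a window, we rescale the solution by $\ell=e^3\lambda(t_0)$ and keep the same notation. The integral of $\Gamma$ in time is unchanged, and $s_0$ becomes $N=s_0-\log\ell$. In the new variables,
\begin{equation}\label{norm}
-5\le\log\lambda\le-1,\qquad\Gamma\ge e^{-2N},\qquad t_1-t_0=o(e^{2N}),\qquad N\to\infty .
\end{equation}
By Lemma \ref{lem:bubble}(i), the values $v(t,s)$ for $s\in[-7,N]$ stay in a fixed compact subset of $S^2\setminus\{-e_3\}$.

Fix $\phi\in C_c^\infty(0,1)$ of integral one, and define
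\[
Z(t)=\int\phi\,e^{Ds}W(v)\,ds,\qquad V=V_{Z(t)},\qquad\eps=v-V\in\R^3 .
\]
By Lemmas \ref{lem:bubble}(i) and \ref{lem:slow},
\begin{equation}\label{Z}
|Z|=(1+o(1))\lambda^D,\qquad\eps=o(1)\text{ locally uniformly in }s,\qquad|Z'|\lesssim\Gamma^{1/2}.
\end{equation}

\begin{proposition}[Exterior estimate]\label{prop:ext}
On a window,
\[
\int_{-7}^Ne^{-2s}\big(|\eps|^2+|\eps_s|^2\big)ds\lesssim\Gamma .
\]
\end{proposition}

\begin{proof}
Let $y=W(v)-Ze^{-Ds}$. By \eqref{dW}, $y_s+Dy=O(|Q|)$ on $[-7,N]$. Moreover $\int\phi\,e^{Ds}y\,ds=0$. Hence
\[
|y(s)|\lesssim\int_{-7}^{\max(s,1)}e^{-D(s-s')}|Q|\,ds' .
\]
Young's inequality and Lemma \ref{lem:Q} bound $e^{-s}y$, and then $e^{-s}y_s$, by $C\Gamma^{1/2}$ in $L^2(-7,N)$. Finally $|\eps|+|\eps_s|\lesssim|y|+|y_s|$.
\end{proof}

For $D=2$ we also need an estimate inside the bubble. It allows for further bubbles at smaller scales, and it uses the bound on the Hopf differential.

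\begin{proposition}[Interior estimate]\label{prop:int}
Let $D=2$. On a window,
\[
\int_{-\infty}^{-6}e^{2s}\big(|\eps|^2+|\eps_s|^2\big)ds\lesssim\Gamma .
\]
\end{proposition}

\begin{proof}
The left-hand side is bounded, so we may assume that $\Gamma(t)$ is small. By Lemma \ref{lem:bubble}(i), $z<0$ and $|\eta|\gtrsim1$ at $s=-6$. Lemma \ref{lem:Q} then gives $|P^\flat(-6)|\ge4|\eta(-6)|-|Q^\flat(-6)|\gtrsim1$. Let
\[
s_2=\sup\{s\le-6:z\ge0\}\in[-\infty,-6),\qquad P_*(s)=P^\flat(-6)\exp\Big(2\int_s^{-6}z\Big).
\]
Then $|P_*|\gtrsim e^{2s}$. On $(s_2,-6)$ we have $z<0$, so \eqref{PQflat} and \eqref{kernel} give
\[
|P-P_*|\lesssim|\rho|+\int_s^{-6}e^{-2(s'-s)}\big(|\sigma^\flat|+|\rho|\big)ds'\lesssim e^s\,\Gamma^{1/2}.
\]
Therefore $e^s|Q|\lesssim e^{-s}|P_*||Q|\lesssim e^{-s}|F|+\Gamma^{1/2}|Q|$, and
\[
\int_{s_2}^{-6}e^{2s}|Q|^2ds\lesssim\Gamma .
\]

On $(s_2,-6)$ we use the coordinate $1/W$, which is smooth on the southern hemisphere. Let $y=1/W(v)-e^{2s}/Z$. By \eqref{dW}, $y_s-2y=O(|Q|)$. By Proposition \ref{prop:ext}, $|y(-6)|\lesssim\Gamma^{1/2}$. Integrating from $-6$,
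\[
e^s|y(s)|\lesssim e^{3s}\Gamma^{1/2}+\int_s^{-6}e^{-3(s'-s)}e^{s'}|Q|\,ds' .
\]
So $e^sy$ is $O(\Gamma^{1/2})$ in $L^2\cap L^\infty(s_2,-6)$, and $e^sy_s$ is $O(\Gamma^{1/2})$ in $L^2(s_2,-6)$. This proves the estimate on $(s_2,-6)$.

If $s_2$ is finite, then $|W(v)|=1$ at $s_2$, while $e^{2s_2}/|Z|\le1/2$ by \eqref{norm} and \eqref{Z}. Thus $|y(s_2)|\ge1/2$, and so $e^{2s_2}\lesssim\Gamma$. By the energy bound, the integral over $(-\infty,s_2)$ is $O(e^{2s_2})$.
\end{proof}

\section{Modulation Estimates}\label{sec:mod}

\begin{theorem}[Persistence of the scale]\label{thm:mod}
There is $c>0$ with the following property. If $[t_0,t_1]$ is a window with $t_0$ close enough to $T$, and if, in the original variables,
\[
\int_{t_0}^{t_1}\Gamma\,dt\le\frac c{|\log\lambda(t_0)|},
\]
then $|\log\lambda(t_1)-\log\lambda(t_0)|\le1/2$.
\end{theorem}

We work in the rescaled variables \eqref{norm} and put $\mathcal D=\int_{t_0}^{t_1}\Gamma\,dt$. The hypothesis implies $N\mathcal D\le c$. Let $w=\log Z$ be a continuous branch and $\alpha=\Im w$. Define
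\[
\eta_V=V_3V-e_3,\qquad\zeta=\eta_V+iRV\in\mathbb C^3 .
\]
Here $i$ is the usual imaginary unit, and the dot and cross products are extended bilinearly to $\mathbb C^3$. The vectors $\eta_V=-V_s/D$ and $RV$ are the derivatives of $V$ with respect to $\Re w$ and $\Im w$. They are orthogonal and have the same length. One checks that
\begin{equation}\label{zeta}
V_t\cdot\zeta=|\eta_V|^2w',\qquad\zeta\times V=i\zeta,\qquad|\zeta|+|\zeta_s|\lesssim|\eta_V|\lesssim e^{-D|s|}.
\end{equation}

\begin{lemma}\label{lem:flux}
Let $\mathcal J=i(\eps_s\cdot\zeta-\eps\cdot\zeta_s)+(\eps\times\eps_s)\cdot\zeta$. For all $s\in\R$,
\begin{gather}
e^{2s}v_t\cdot\zeta=\mathcal J_s+O\big(|\eta_V|(|\eps|^2+|\eps_s|^2)\big),\qquad|\mathcal J|\lesssim|\eta_V|(|\eps|+|\eps_s|),\label{J1}\\
e^{2s}z_t=\partial_s(Rv\cdot v_s),\qquad\Re\mathcal J=-Rv\cdot v_s+O(|\eps||\eps_s|).\label{J2}
\end{gather}
\end{lemma}

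\begin{proof}
Let $\mathcal L=\partial_s^2+D^2R^2+2D^2|\eta_V|^2$. Since $V$ is stationary, $\mathcal LV=0$. Applying $\partial_s$ and $R$ to this equation shows that $\mathcal L\zeta=\beta V$ for a scalar $\beta=O(|\eta_V|^2)$. By \eqref{red},
\[
e^{2s}v_t=v\times\mathcal L\eps=V\times\mathcal L\eps+\partial_s(\eps\times\eps_s)+D^2\eps\times R^2\eps .
\]
By \eqref{zeta},
\[
(V\times\mathcal L\eps)\cdot\zeta=i\,\mathcal L\eps\cdot\zeta=i\,\partial_s(\eps_s\cdot\zeta-\eps\cdot\zeta_s)+i\beta\,\eps\cdot V .
\]
As $\eps\cdot V=-|\eps|^2/2$, we obtain \eqref{J1}. The first identity in \eqref{J2} is the third component of \eqref{red}. For the second, use $RV\cdot V_s=0$ to write
\[
Rv\cdot v_s=\eps_s\cdot RV-\eps\cdot RV_s+R\eps\cdot\eps_s .\qedhere
\]
\end{proof}

Let $\chi$ be a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Write $\chi_k=\chi(\cdot-k)$.

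\begin{proof}[Proof of Theorem \ref{thm:mod} for $D\ge3$]
We use the conserved spin density $1-z$, from which we remove the contribution of the exterior radiation:
\[
\mathcal M=\int e^{2s}\Big[\chi_0(1-z)+(\chi_{N-1}-\chi_0)\big(1-V_3+\eta_V\cdot v\big)\Big]ds .
\]
We have $\eta_V\cdot v=\eta_V\cdot\eps$, and $e^{2s}|\eta_V|\lesssim e^{-s}$ for $s\ge0$. Hence \eqref{Z} and dominated convergence give
\begin{equation}\label{Mlam}
\mathcal M=c_D\lambda^2+o(1),\qquad c_D=\int\frac{2e^{2s}}{1+e^{2Ds}}\,ds>0 .
\end{equation}

Since $\partial_t\eta_V\cdot V=-\eta_V\cdot V_t=\partial_tV_3$, we have
\[
\partial_t(1-V_3+\eta_V\cdot v)=\eta_V\cdot v_t+\partial_t\eta_V\cdot\eps .
\]
Differentiate $\mathcal M$, use Lemma \ref{lem:flux} and integrate by parts. By \eqref{J2}, the two fluxes on the support of $\chi_0'$ cancel up to quadratic terms. We are left with
\[
|\mathcal M'|\lesssim\int_0^Ne^{-Ds}\big(|\eps|^2+|\eps_s|^2\big)ds+e^{-DN}\int_{N-1}^N\big(|\eps|+|\eps_s|\big)ds+|Z'|\int_0^Ne^{(2-D)s}|\eps|\,ds .
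\]
We apply Proposition \ref{prop:ext} to each term. The first is $O(\Gamma)$. The second is $O(e^{-(D-1)N}\Gamma^{1/2})=O(\Gamma)$ by \eqref{norm}. The third is $O(N^{1/2}\Gamma)$ by \eqref{Z} and the Cauchy--Schwarz inequality, because $D\ge3$. So $|\mathcal M(t_1)-\mathcal M(t_0)|\lesssim N^{1/2}\mathcal D\le c$. By \eqref{Mlam} and \eqref{norm}, the conclusion follows if $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod} for $D=2$]
For integers $0\le k\le N-2$, let
\[
G_k=\int\chi_k\,e^{2s}\,\eps\cdot\frac\zeta{\bar Z}\,ds .
\]
For $s\ge0$ we have $\zeta/\bar Z=2e^{-2s}(1,i,0)+O(e^{-4s})$. The leading term does not depend on $Z$, and the derivatives of the remainder with respect to $Z$ and $\bar Z$ are $O(e^{-4s})$. With \eqref{Z}, this gives
\[
|\partial_t(\zeta/\bar Z)|\lesssim\Gamma^{1/2}\min(e^{2s},e^{-4s}),\qquad s\in\R .
\]
Moreover $\int e^{2s}|\eta_V|^2ds=\frac\pi2|Z|$. Differentiating $G_k$ and using \eqref{zeta} and \eqref{J1}, we obtain
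\begin{equation}\label{Gk}
\frac\pi2e^{i\alpha}w'+G_k'=b_k+\int\chi_k\,\mathfrak e\,ds,
\end{equation}
where
\[
b_k=\frac1{\bar Z}\Big(w'\int(1-\chi_k)e^{2s}|\eta_V|^2ds-\int\chi_k'\,\mathcal J\,ds\Big).
\]
The function $\mathfrak e$ does not depend on $k$, and
\[
|\mathfrak e|\lesssim e^{-2|s|}\big(|\eps|^2+|\eps_s|^2\big)+\Gamma^{1/2}\min(e^{4s},e^{-2s})|\eps| .
\]
By Propositions \ref{prop:ext} and \ref{prop:int}, $\int_{-\infty}^N|\mathfrak e|\,ds\lesssim\Gamma$.

Set $G_{-1}=0$, $b_{-1}=\frac\pi2e^{i\alpha}w'$, $d_{-1}=\Gamma^{1/2}$, and
\[
B_k=G_{k+1}-G_k\quad(k\ge-1),\qquad d_k^2=\int_k^{k+2}e^{-2s}\big(|\eps|^2+|\eps_s|^2\big)ds+e^{-2k}\Gamma\quad(k\ge0).
\]
Take differences in \eqref{Gk}, and use \eqref{J1}, \eqref{Z} and the two coercivity estimates. For $-1\le k\le N-3$ we get
\begin{equation}\label{Bk}
B_k'=b_{k+1}-b_k+\nu_k,\qquad|B_k|\lesssim e^kd_k,\qquad|b_k|\lesssim e^{-k}d_k,\qquad\sum_k\big(d_k^2+|\nu_k|\big)\lesssim\Gamma .
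\end{equation}
The bound on $b_k$ holds up to $k\le N-2$.

Let $I=[t_0,t_1]$. If $|I|<1$, then $|w(t_1)-w(t_0)|\lesssim\mathcal D^{1/2}$ by \eqref{Z}, and we are done. Otherwise, let $n\ge0$ be the largest integer with $e^{2n}\le|I|$. By \eqref{norm}, $n\le N-3$. Put $\delta_k=\|d_k\|_{L^2(I)}$. For $k<n$, \eqref{Bk} gives
\[
\sup_I|B_k|^2\le\frac1{|I|}\int_I|B_k|^2+2\int_I|B_k||B_k'|\lesssim\delta_k^2+\delta_{k+1}^2+\sup_I|B_k|\int_I|\nu_k| .
\]
Hence $\sup_I|B_k|\lesssim\delta_k+\delta_{k+1}+\int_I|\nu_k|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sumB}
\sum_{k=-1}^{n-1}\sup_I|B_k|\lesssim(N\mathcal D)^{1/2}+\mathcal D\lesssim c^{1/2}.
\end{equation}

We now correct $w$ one radius at a time. Define
\[
w_{-1}=w,\qquad w_{k+1}=w_k+\frac2\pi e^{-i\alpha_k}B_k,\qquad\alpha_k=\Im w_k ,
\]
and define $q_k$ by
\[
w_k'=\frac2\pi e^{-i\alpha_k}b_k+q_k .
\]
Then $q_{-1}=0$, and by \eqref{Bk},
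\[
q_{k+1}=q_k+\frac2\pi\Big[\big(e^{-i\alpha_k}-e^{-i\alpha_{k+1}}\big)b_{k+1}+e^{-i\alpha_k}\big(\nu_k-i\alpha_k'B_k\big)\Big].
\]
Since $|\alpha_{k+1}-\alpha_k|\le|B_k|$ and $|\alpha_k'|\le|b_k|+|q_k|$, it follows that
\[
|q_{k+1}|\le(1+|B_k|)|q_k|+C\big(d_k^2+d_{k+1}^2+|\nu_k|\big).
\]
With \eqref{Bk} and \eqref{sumB}, this gives $|q_n|\lesssim\Gamma$. Also $\int_I|b_n|\lesssim|I|^{1/2}e^{-n}\delta_n\lesssim\mathcal D^{1/2}$. Therefore
\[
|w(t_1)-w(t_0)|\le2\sup_I|w-w_n|+\int_I|w_n'|\,dt\lesssim c^{1/2}.
\]
As $\Re w=2\log\lambda+o(1)$, the conclusion follows if $c$ is small.
\end{proof}

\section{Completion of the proof of Theorem \ref{thm:main}}

Suppose that $T<\infty$. By Corollary \ref{cor:present} and \eqref{lamsmall}, $\lambda$ is positive on $[t_*,T)$ and tends to zero. Choose $t_1$ so close to $T$ that Theorem \ref{thm:mod} applies to every window in $[t_1,T)$. Define
\[
t_{j+1}=\inf\big\{t>t_j:\ |\log\lambda(t)-\log\lambda(t_j)|\ge1\big\},\qquad j\ge1 .
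\]
Since $\lambda\to0$, we have $t_{j+1}<T$ for every $j$. By Lemma \ref{lem:bubble}(ii), $t_{j+1}>t_j$, the interval $[t_j,t_{j+1}]$ is a window, and
\[
\frac34\le|\log\lambda(t_{j+1})-\log\lambda(t_j)|\le\frac54 .
\]
In particular $|\log\lambda(t_j)|\le|\log\lambda(t_1)|+2j$. By Theorem \ref{thm:mod},
\[
\int_0^T\Gamma\,dt\ge\sum_{j\ge1}\int_{t_j}^{t_{j+1}}\Gamma\,dt\ge\sum_{j\ge1}\frac c{|\log\lambda(t_1)|+2j}=\infty .
\]
This contradicts Theorem \ref{thm:L2}. Hence $T=\infty$. The symmetry $\Phi(x,t)\mapsto-\Phi(x,-t)$ gives existence for negative times. \qed

\end{document}
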